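\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,enumitem,geometry,hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{problem}{Fixed Table Problem}
\newtheorem*{mtheorem}{Finite Type in Almost Every Direction}
\newtheorem*{mtheoremI}{Main Theorem I}
\newtheorem*{mtheoremII}{Main Theorem II}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\title{Typical Directions in Rational Billiards with Spy Mirrors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
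A \emph{spy mirror} is a segment that reflects on one side and is transparent on the other. The billiard in a rational polygon with spy mirrors is not invertible. A direction is \emph{of finite type} if its trajectories reach the attractor in bounded time, and \emph{of infinite type} if the image of the phase space never stops shrinking. We prove the analogue of the Kerckhoff--Masur--Smillie theorem for these billiards. On every rational table, with any number of spy mirrors,
\begin{itemize}[leftmargin=4mm,itemsep=1mm]
\item[-] the directions of finite type contain an open set of full measure;
\item[-] in almost every direction, each trajectory equidistributes with respect to one of finitely many absolutely continuous measures.
\end{itemize}
This follows from a theorem on lines of interval translation maps: if the translations of an arbitrary such map are moved at positive speeds, then almost every resulting map is of finite type.
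\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Billiards in rational polygons give rise to interval exchange transformations (IETs). Boshernitzan and Kornfeld \cite{BK} observed that if one-sided mirrors are placed on the table, the return maps are still piecewise translations but are no longer injective. Such maps are called \emph{interval translation maps} (ITMs). An ITM $T\colon I\to I$ is of \emph{finite type} if the sets $T^n(I)$ stabilize, in which case it is an IET on the limit set. Otherwise it is of \emph{infinite type}. The first infinite type map was found in \cite{BK}.

For ordinary billiards, Kerckhoff, Masur and Smillie \cite{KMS} proved that on \emph{every} rational table almost every direction is uniquely ergodic. With spy mirrors, a more basic question comes first.

\begin{problem}
Given a rational polygon with spy mirrors, is almost every direction of finite type?
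\end{problem}

ITMs whose parameters have rank at most two over $\mathbb Q$ are of finite type \cite{BK}, which settles the problem for some arithmetic tables. The other prevalence results that we know of concern typical points of a multi-parameter family. Finite type has full measure in the Bruin--Troubetzkoy family \cite{BT}, among double rotations \cite{SIA,BC,AFHS}, and among ITMs on three intervals \cite{Volk}. Drach, Staresinic and van Strien \cite{DSS,DSS26} proved that it holds on an open and dense set for any number of intervals. However, a single table traces only a curve in the space of ITMs. No genericity theorem in that space, topological or metric, says what happens on a given curve.

In this paper we adapt the perturbation method of \cite{DSS} to a single parameter and solve the problem.

\begin{mtheorem}
For every rational polygon with spy mirrors, the directions of finite type contain an open set of full measure.
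\end{mtheorem}

\subsection{Billiards with spy mirrors}

A \emph{table} is a polygon $Q$ together with finitely many segments in $Q$, each with a reflecting side and a transparent side. These segments and the sides of $Q$ are the \emph{walls}. The table is \emph{rational} if the linear parts of the reflections in the walls generate a finite group $D$. For a direction $\theta$, the billiard is a semiflow $\Phi^\tau_\theta$ on $M=Q\times D$, where the point $(q,d)$ moves in the direction $d\theta$. Endpoints and crossing points of walls are \emph{singular}, and we discard the trajectories that hit them. The direction $\theta$ is of \emph{finite type} if, up to a null set, $\Phi_\theta^\tau(M)$ does not depend on $\tau$ for large $\tau$.

\subsection{Twisting families}

Let $I\subset\R$ be a finite union of intervals $[a,b)$ with disjoint closures. A set $\cC$ of $r$ interior points, the \emph{discontinuities}, cuts $I$ into half-open \emph{branches} $I_a$. An ITM is a map $T(x)=x+\gamma_a$, $x\in I_a$. We assume that the closure of $T(I)$ lies in the interior of $I$.

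\begin{definition}[Twisting family]
A \emph{twisting family} is a family of ITMs
\[
T_t(x)=x+\gamma_a+t\,h_a,\qquad x\in I_a,
\]
where $t$ ranges over an open interval $J$ and every $h_a$ is positive.
\end{definition}

Our statements are local in $t$. After rescaling and shrinking $J$, we may therefore assume that $1\le h_a\le H$, and that for some $\lambda>0$ the points of $\cC\cup\partial I$ are more than $2\lambda$ apart and each $T_t(I)$ is more than $2\lambda$ away from $\partial I$.

Put $X_n=T^n(I)$ and $X=\bigcap_n X_n$. Each $\beta\in\cC$ has two one-sided \emph{critical orbits} $T^k(\beta^\pm)$. Let $Z_n\subset I$ be the set of their points with $1\le k\le n$. We work with two quantities,
\[
\ell(n)=|X_n\setminus X_{n+1}|,\qquad \eps(n)=d(Z_n,\cC).
\]
The first is the mass lost at step $n$. The second measures how close $T$ is to having a \emph{connection}, that is, a critical orbit landing on a discontinuity. In a family we write $\ell_t(n)$, $\eps_t(n)$, $Z_n(t)$, and so on.

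\begin{definition}[Irreducibility]
An ITM is \emph{irreducible} if it has no connections and each critical orbit accumulates on each discontinuity. A twisting family is \emph{irreducible} if all of its members without connections are irreducible. The \emph{exceptional set} $E$ of a family is the set of $t$ for which $T_t$ is irreducible and of infinite type.
\end{definition}

\subsection{Summary of results}

\begin{mtheoremI}[Finite type along every twisting family]
In every twisting family, the parameters of finite type contain an open set of full measure. For almost every $t$, the map $T_t$ has finitely many minimal sets, each of them is a finite union of intervals, and every orbit enters one of them and equidistributes in it with respect to Lebesgue measure.
\end{mtheoremI}

\begin{mtheoremII}[Typical directions on every table]
For every rational table, the directions of finite type contain an open set of full measure. For almost every $\theta$ there are finitely many absolutely continuous $\Phi_\theta$-invariant probability measures such that every trajectory equidistributes with respect to one of them.
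\end{mtheoremII}

The second theorem is deduced from the first in Appendix~\ref{app}. By Fubini's theorem, Main Theorem I also contains the conjecture of \cite{BK} that almost every ITM is of finite type. Its point, however, is that no line is exceptional.

The proof has three steps.

\begin{theoremA}[Blow-up]
Suppose that some twisting family has $|E|>0$. Then there are twisting families $G^j$ converging to an irreducible twisting family $G$, all with the same branches and the same bounded parameter interval $J$, such that $|J\setminus E(G^j)|\to0$.
\end{theoremA}

\begin{theoremB}[Irreducible families have small loss]
An irreducible twisting family has a parameter $t$ such that, for every integer $K\ge1$, we have $K\ell_t(n)<\eps_t(Kn)$ for infinitely many $n$.
\end{theoremB}

\begin{theoremC}[Small loss removes a discontinuity]
There are $K,c>0$, depending only on $r$ and $H$, with the following property. Suppose that $T_t$ is of infinite type and
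\[
K\ell_t(n)<\min\{\eps_t(Kn),\ \lambda,\ d(t,\partial J)\}.
\]
Then $|J_t\setminus E|\ge c|J_t|$ for some interval $J_t\subset J$ centred at $t$.
\end{theoremC}

\begin{proof}[Proof of the first assertion of Main Theorem I]
Suppose that some family has $|E|>0$, and take $G^j\to G$ from Theorem A. By Theorem B, the inequality in Theorem C holds for $G$ at some $t$ and $n$. It is an open condition, so it holds for all $G^j$ with large $j$ on a fixed parameter interval $W$. Each $t\in W\cap E(G^j)$ is then the centre of an interval $J_t$ as in Theorem C. The Vitali covering lemma gives
\[
|J\setminus E(G^j)|\ge \tfrac c5\,|W\cap E(G^j)|,
\]
which contradicts Theorem A. Hence $|E|=0$ for every family, and by Corollary~\ref{cor:reduction} almost every parameter is of finite type.

Each function $t\mapsto\ell_t(n)$ is piecewise affine. So the finite type parameters form a countable union of intervals and points, and the interior of this set has full measure.
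\end{proof}

The second assertion is proved in Section~\ref{sec:equi}.

\subsection{Main idea of the proof}

We take the central idea from \cite{DSS}. A critical orbit with a fixed itinerary depends linearly on the parameters. One can therefore adjust critical connections so that a gap in the image falls on a discontinuity, which is then removed from the attractor. In \cite{DSS} this is done near eventually periodic maps, using all the parameters and a linear independence theorem that allows each connection to be adjusted separately.

We have only one parameter, and we do not know that our line contains an eventually periodic map. We replace linear independence by a separation of time scales. The $n$-th point of an orbit moves at speed comparable to $n$, so a long orbit can be adjusted while much shorter ones hardly move.

The main difficulty is that a gap aimed at a discontinuity may be filled on the way by the image of another branch. This could conceivably happen for every direction in which we aim. We avoid it by first steering the gap into a band of periodic orbits. In an irreducible family no critical orbit enters such a band, so nothing can fill the gap while it drifts across to the discontinuity on the far side.

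\subsection{Overview of related work}

Billiards with spy mirrors were studied by Skripchenko and Troubetzkoy. They related the square with one mirror to double rotations \cite{ST1}, and proved that the entropy is zero in general \cite{ST2}. For the topology of attractors of ITMs, see \cite{SchT}. Recent work on infinite type maps includes \cite{AAFHS}.

Several of our steps have models in the invertible theory. The estimates of Section~\ref{sec:A} are of the kind used in \cite{Bo85,KMS,MW}. Proposition~\ref{prop:periodic} extends Masur's theorem on periodic directions \cite{Masur}. Its proof, and that of Lemma~\ref{lem:return}, collect short connections one at a time, as in \cite{KMS} and in the arguments of Smillie \cite{Smillie} and Vorobets \cite{Vor}. Signed points are used as in \cite{DSS}, and Lemma~\ref{lem:noentry} plays the role of the correspondence property of that paper.

\subsection{Organization of the paper}

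Section~\ref{sec:prelim} contains elementary lemmas and the reduction to irreducible maps. Theorems A, B and C are proved in Sections~\ref{sec:A}, \ref{sec:B} and \ref{sec:C}. Section~\ref{sec:equi} proves equidistribution and lists some questions. Appendix~\ref{app} codes the billiard by twisting families.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}

We write $B(x,\rho)=(x-\rho,x+\rho)$. Splitting each point $x$ into its two sides $x^-$ and $x^+$ gives the space of \emph{signed points} of $I$. It is compact in the order topology, half-open intervals correspond to clopen sets, and $T$ acts on it continuously. Minimal sets are taken in this space. Let $\cC^\pm$ be the set of signed discontinuities.

A signed point is \emph{alive} if it has an infinite backward orbit. A point $x$ is \emph{transient} if neither $x^+$ nor $x^-$ is alive.

A \emph{word} is a finite sequence of branches. A point or an interval \emph{follows} the word $\omega=a_0\dots a_{n-1}$ if its $k$-th iterate lies in $I_{a_k}$ for all $k<n$. An interval \emph{pulls back} along $\omega$ if it is the $n$-th iterate of an interval following $\omega$. If $x$ follows $\omega$ under both $T_s$ and $T_t$, then
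\begin{equation}\label{eq:speed}
T_s^k(x)-T_t^k(x)=(s-t)z_k,\qquad z_k=h_{a_0}+\dots+h_{a_{k-1}}\in[k,Hk].
\end{equation}
Thus all points of an orbit move in the same direction, and later points move faster. The word persists until one of these points meets $\cC$. In particular, only countably many parameters have a connection.

\subsection{Pullbacks and loss of mass}

\begin{lemma}[Pullback Lemma]\label{lem:pull}
Let $V$ be an open interval with $|V|<\lambda$ and $V\cap Z_n(t)=\emptyset$. Let $y_n\mapsto\dots\mapsto y_0$ be a $T_s$-orbit of signed points with word $\omega$ that stays at least $\lambda$ away from $\partial I$. If $y_0-(s-t)z\in V$ for all $z\in[1,Hn]$, then $V$ pulls back along $\omega$ under $T_t$.
\end{lemma}

\begin{proof}
Let $V_i$ be the translate of $V$ obtained by undoing the last $i$ translations of $\omega$ at the parameter $t$. By assumption $V_i$ contains $y_i$, so $V_i\subset I$. Suppose that $i\ge1$ is the first index for which $V_i$ is not contained in the branch of $y_i$. Then $V_i$ contains an endpoint of this branch. That endpoint is a discontinuity whose critical orbit lands in $V$ after $i$ steps, a contradiction.
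\end{proof}

Put $F_n=X_n\setminus X_{n+1}$. These sets are disjoint and $F_{n+1}\subset T(F_n)$. Hence $\ell$ is non-increasing and summable, so $n\ell(n)\to0$. The map is of finite type exactly when some $\ell(n)$ vanishes. Each $|X_n|$ is a continuous, piecewise affine function of the translations.

\begin{lemma}\label{lem:loss}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item If $V$ pulls back under $T_s$ along two words of length $m+1$ with different last letters, then $|V|\le \ell_t(m)+H(m+1)|s-t|$.
\item If $k\ge2$ and $4\ell(k-1)<\lambda$, then every point of $F_k$ is within $2\ell(k-1)$ of $Z_{k+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{eq:speed}, a subinterval of $V$ of length $|V|-H(m+1)|s-t|$ pulls back along both words under $T_t$. It is the image of two disjoint subsets of $X_m(t)$, so its length is at most $\ell_t(m)$.

(b) Suppose that $x\in F_k$ and that $V=B(x,2\ell(k-1))$ misses $Z_{k+1}$. Apply Lemma~\ref{lem:pull} with $s=t$ to orbits starting in $T(I)$. Since $x\in X_k$, we get $V\subset X_{k-1}$. If $V$ met $X_{k+2}$, we would get $V\subset X_{k+1}$, which is false. Thus $V\subset F_{k-1}\cup F_k\cup F_{k+1}$, a set of measure at most $3\ell(k-1)<|V|$.
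\end{proof}

A \emph{periodic interval} is an open interval that follows a word whose total translation is zero. Any interval whose iterates never meet $\cC$ produces one. Indeed, two of its iterates overlap, say $U$ and $T^p(U)=U+c$. They have the same itinerary, so $T^{kp}(U)=U+kc$ for all $k$, and $c=0$.

\begin{lemma}[Closing Lemma]\label{lem:closing}
Let an open interval $U$ follow a word of length $p$ under $T_t$, with total translation $c$, where $|c|<\min\{|U|,\lambda\}$. Then $\eps_t(p)\le|c|$. If $t^*=t-c/z_p\in J$, then $U$ contains a periodic interval of $T_{t^*}$ of length $|U|-|c|$ with the same word.
\end{lemma}

\begin{proof}
Let $(L,R)\supset U$ be the maximal open interval following the word. By symmetry assume that $c\le0$. The orbit of $R^-$ meets an endpoint of a branch before time $p$. This endpoint is a discontinuity, because $R$ is within $\lambda$ of $T_t(I)$. Since $(R+c)^-$ follows the word too, $p$ steps later the orbit is at distance $|c|$ from that discontinuity. The second claim follows from \eqref{eq:speed}.
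\end{proof}

In particular, a map without connections has no periodic points, and all of its orbits come arbitrarily close to $\cC$.

\begin{lemma}\label{lem:basin}
Let $O$ be a forward invariant clopen set of signed points. If the orbit of an alive point enters $O$, then that point belongs to $O$.
\end{lemma}

\begin{proof}
Let $O_n$ be the set of points that first enter $O$ at time $n$. These sets are clopen and disjoint, and $O_n=T^{-1}(O_{n-1})$ for $n\ge2$. For large $n$, the set $O_n$ contains no signed endpoint of a branch, so each of its maximal intervals is mapped onto a maximal interval of $O_{n-1}$. The lengths of all these intervals are therefore bounded below, and $O_n$ is eventually empty. An alive point in $O_k$ with $k\ge1$ would have preimages in every later $O_n$.
\end{proof}

\subsection{Minimal sets and induced maps}

In this subsection $T$ has no connections, so every minimal set contains a signed discontinuity.

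\begin{lemma}\label{lem:twosided}
A minimal set $Y$ that contains one side of a discontinuity contains both.
\end{lemma}

\begin{proof}
Suppose that $\beta^+\in Y$ and $\beta^-\notin Y$; the other case is symmetric. Choose $u<\lambda$ such that, for each $e\in\cC^\pm\setminus Y$, the one-sided interval of length $u$ at $e$ misses $Y$. Let $y_0=\beta^+,y_1,y_2,\dots$ be a backward orbit in $Y$. Its points are distinct, and only $y_0$ is a discontinuity.

We claim that $(y_k-u,y_k)$ misses $Y$ for every $k$. Assume this for $k$. If $(y_{k+1}-u,y_{k+1})$ contains a discontinuity, let $\beta_*$ be the rightmost one. Then $T(\beta_*^+)\in(y_k-u,y_k)$, so $\beta_*^+\notin Y$, and $y_{k+1}\in(\beta_*,\beta_*+u)$ contradicts the choice of $u$. So the interval is mapped onto $(y_k-u,y_k)$ and misses $Y$. We have obtained infinitely many disjoint intervals of length $u$, which is impossible.
\end{proof}

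Thus $T$ is irreducible exactly when every minimal set contains $\cC^\pm$. In that case all signed discontinuities are alive. Also, by compactness, all orbits enter any given one-sided neighbourhood of a discontinuity within a bounded time.

\begin{definition}[Induced map]\label{def:induced}
Let $S$ be the set of discontinuities in a minimal set $Y$. Let $w<\min\{\lambda,d(Y,\cC\setminus S)\}$ differ from all distances between a point of a critical orbit and a discontinuity. For $e=\beta^+$ with $\beta\in S$, let $n_e\ge1$ be the first time $n$ at which $[T^n(e),T^n(e)+w]$ meets $\cC$, and put $G=T^{n_e}$ on $[\beta,\beta+w)$. Define $G$ on $[\beta-w,\beta)$ symmetrically. We call $G$ the \emph{induced map at scale $w$}.
\end{definition}

The discontinuity met at time $n_e$ belongs to $S$. Hence $G$ is an ITM on $\bigcup_{\beta\in S}[\beta-w,\beta+w)$ with discontinuity set $S$. It need not be a first return map. The construction depends on finitely many strict inequalities. So the same words define a \emph{continuation} of $G$ for all nearby $T$ and $w$, and a twisting family induces a twisting family. For $G$ and its continuations, a $T$-orbit from the domain of $G$ stays away from $\cC\setminus S$, and comes close to $S$ only at the times of its $G$-orbit.

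\begin{lemma}\label{lem:induced}
Let $T$ have no connections.
\begin{enumerate}[label=(\alph*)]
\item Every induced map is irreducible.
\item If $T$ is not irreducible, then no sufficiently close map is irreducible.
\item If each minimal set has an induced map of finite type, then $T$ is of finite type.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds because the critical orbits of $S$ are dense in $Y$. For (b), choose $Y$ with $S\neq\cC$. The continuation of $G$ keeps the critical orbits of $S$ away from $\cC\setminus S$.

For (c), the set $X(G)$ is clopen and contains both sides of each point of $S$. So $X(T)\supset X(G)$ contains a neighbourhood of $S$. Every orbit accumulates on a minimal set, and hence enters one of these neighbourhoods. By compactness it does so within a bounded time $n$, so $X_n=X$.
\end{proof}

\begin{corollary}\label{cor:reduction}
If $|E|=0$ for every twisting family, then in every twisting family almost every parameter is of finite type.
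\end{corollary}

\begin{proof}
We may take $w$ rational, so countably many induced families suffice. By Lemma~\ref{lem:induced}, an infinite type parameter without connections lies in the exceptional set of one of them.
\end{proof}

\section{Blowing up the exceptional set}\label{sec:A}

\subsection{Close approaches are rare}

In the next two lemmas, $W$ is a parameter interval whose concentric double lies in $J$.

\begin{lemma}\label{lem:jump}
Let $x$ be a signed point and $P\supset\cC$ a finite set. Let $w\le n_0|W|$ and $\eta<1/8$. Consider the first time $n\ge1$ with $d(T_t^n(x),P)<w$. The set of $t\in W$ for which $n\ge n_0$ and $d(T_t^n(x),P)\le\eta w$ has measure at most $8\eta\,\#P\,|W|$.
\end{lemma}

\begin{proof}
For such a $t$, let $p\in P$ be the point approached. Let $t^*$ be the parameter at which the same word takes $x$ to $p$, and put $U=B(t^*,w/4z_n)$. By \eqref{eq:speed}, for every parameter in $U$ the time $n$ is the first at which the orbit is within $w/2$ of $P$. So a parameter in $U$ determines $n$ and the word, and it belongs to at most $\#P$ of the intervals $U$. These intervals lie in the double of $W$. Finally, $t$ lies in the concentric subinterval of $U$ of length $4\eta|U|$.
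\end{proof}

Call $t$ \emph{$(w,\kappa)$-slow} if some open interval of length $w$, within $5w$ of $\cC$, follows a word whose total translation is at most $\kappa w$ in absolute value.

\begin{lemma}\label{lem:slow}
Let $w\le\min\{\lambda,n_0|W|\}$ and $\kappa<1/100$. Suppose that $n_0=1$, or that $\eps_t(n_0)>\kappa w$ on $W$. Then the $(w,\kappa)$-slow parameters in $W$ have measure at most $C\kappa|W|$, where $C$ depends only on $r$.
\end{lemma}

\begin{proof}
Fix a grid of mesh $w/10$ in the $6w$-neighbourhood of $\cC$. Let $U$ be an interval as in the definition, with a word of length $p$. Choose a grid point $y$ within $w/10$ of its centre. The first time $p'\le p$ at which the orbit of $y$ comes within $w/10$ of $P=\cC\cup\{y\}$ is a return near $y$.

Both $T^{p'}(y)$ and $T^p(y)$ lie in $U$. So the first $p+p'$ letters of the itinerary of $y$ have periods $p$ and $p'$. By the Fine--Wilf theorem \cite{FW}, they also have period $\gcd(p,p')$. The translation over this period is a fraction of the translation over $p'$, so minimality of $p'$ gives $p'\mid p$. Hence $|T^{p'}(y)-y|\le\kappa w$, and $p'\ge n_0$ by Lemma~\ref{lem:closing}. Now apply Lemma~\ref{lem:jump} at scale $w/10$ to each grid point.
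\end{proof}

\subsection{Proof of Theorem A}

We prove Theorem A together with the following statement.

\begin{proposition}\label{prop:thick}
In any twisting family, $\limsup_n n\,\eps_t(n)>0$ for almost every $t$ such that $T_t$ is irreducible and $|X(t)|>0$.
\end{proposition}

\begin{proof}[Proof of Theorem A and Proposition~\ref{prop:thick}]
Let $A$ be a set of irreducible parameters with $|A|>0$. We may assume that $A\subset W$. Using Lemma~\ref{lem:slow}, and Lemma~\ref{lem:jump} at the successive scales $2w,\eta_1w,\eta_2w,\dots$, choose $\kappa>0$ and $\eta_1>\eta_2>\dots>0$ with the following property. For every small $w$, all $t\in W$ outside a set of measure $|A|/2$ satisfy:
\begin{enumerate}[label=(R\arabic*)]
\item for every $L$, on its $L$-th visit to the $2w$-neighbourhood of $\cC$, each critical orbit is at least $\eta_Lw$ away from $\cC$;
\item $t$ is not $(w,\kappa)$-slow.
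\end{enumerate}
Then some density point $t$ of $A$, with $t\in A$, satisfies (R1) and (R2) along a sequence $w=w_j\to0$. We pass to subsequences freely.

\emph{The limit map.} Let $n_e$ be the times in Definition~\ref{def:induced} at scale $w$. By (R2), the points $T^k(e)$ with $k<n_e$ that lie within $5w$ of $\cC$ are $\kappa w$-separated. So there are at most $L_0$ such points up to and including time $n_e$, with $L_0$ independent of $j$. We may assume that their distances from $\cC$, divided by $w$, converge. By (R1) the limits are positive. Choose $\rho\in(1,2)$ different from all of them.

Induce at scale $\rho w$, and let $N=N_j$ be the largest inducing time. We may assume that it is attained on a fixed branch $e_0$. All the inequalities defining the induced map hold with a margin proportional to $w$. So it has a continuation to the parameters $t+sw/N$ for $|s|<s_0$, where $s_0$ is independent of $j$. Rescale its intervals to length $2$ and put them in a fixed position. We obtain families $\tilde G^j_s$ converging to a family $\tilde G_s$ of ITMs. The speeds of $\tilde G$ are non-negative, and the speed on $e_0$ is positive.

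One step of $\tilde G_0^j$ contains at most $L_0$ visits of the $T_t$-orbit to the $2w$-neighbourhood of $\cC$. So (R1) shows that $\tilde G_0$ has no connections. By Lemma~\ref{lem:induced}(a),(b) it is irreducible. Hence every $\tilde G_0$-orbit enters $e_0$ within some fixed number $k_0$ of steps.

\emph{The proposition.} For large $j$, the first $k_0+1$ steps of a critical orbit of $\tilde G_0^j$ take at least $N$ iterates of $T_t$. Therefore $\eps_t(N)\ge\eta_{(k_0+1)L_0}w$. Every orbit enters the domain of the induced map in bounded time, so $X(t)$ is covered by $2rN$ intervals of length $2w$. Thus $N\eps_t(N)\ge c|X(t)|$ with $c>0$ independent of $j$, and $N\to\infty$. Since $A$ was arbitrary, the proposition follows.

\emph{Theorem A.} Take $A=E$. Induce $\tilde G_0$ at a scale so small that all inducing times exceed $k_0$. The continuations give twisting families $G^j\to G$ on an interval $J$ around $0$. The speeds of $G$ are positive, because each of its words contains $e_0$.

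By Lemma~\ref{lem:induced}(a),(c), if $s\in J$ and $t+sw/N\in E$, then $s\in E(G^j)$. Since $t$ is a density point, $|J\setminus E(G^j)|\to0$. Lemma~\ref{lem:induced}(b) now shows that the family $G$ is irreducible.
\end{proof}

\section{Irreducible families have small loss}\label{sec:B}

We show that in an irreducible family $|X(t)|$ is continuous and not identically zero.

In this section we work with sequences indexed by $j$, and we suppress the index. Fix a non-principal ultrafilter on $\mathbb N$. Limits are taken along it, and a statement is said to hold if it holds for a set of indices in the ultrafilter. We write $a\ll b$ if $a/b\to0$. Otherwise $a\ge\delta b$ for a constant $\delta>0$, and we write $a\gtrsim b$ or $b\lesssim a$. Constants do not depend on $j$.

\subsection{Periodic intervals}

\begin{proposition}\label{prop:periodic}
In every twisting family, the parameters with a periodic interval are dense.
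\end{proposition}

\begin{proof}
Suppose that there are none near a parameter $t_0$ without connections. Consider triples $(t,w,n)$ with $t\to t_0$ and $w\to0$. Call $e\in\cC^\pm$ \emph{linked} if, for some $k\lesssim n$,
\[
d(T_t^k(e),\cC)\ll w\qquad\text{and}\qquad\min_{0<i<k}d(T_t^i(e),\cC)\gtrsim w.
\]
The \emph{successor} of $e$ is the discontinuity approached at time $k$, taken with the sign of $e$. Call the triple \emph{admissible} if every unlinked critical orbit stays at distance $\gtrsim w$ from $\cC$ at times $1,\dots,n$. The triple $(t_0,w,1)$ is admissible. Admissible triples have the following two properties.

First, every chain of successors ends at an unlinked point. Indeed, a cycle would give an interval of length $\gtrsim w$ following a word with translation $\ll w$, and Lemma~\ref{lem:closing} would give a periodic interval. It follows that, for a small constant $c>0$, an orbit at distance $b$ from $\cC$ with $w\lesssim b\le cw$ stays at distance $\gtrsim w$ for the next $n$ steps. This is because it runs along a chain of successors and then along an unlinked orbit.

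Second, an unlinked orbit stays at distance $\gtrsim w$ up to time $Kn$, for every constant $K$. Suppose that it stays $\delta w$ away up to time $Kn$, with $\delta\le c$, and first comes closer at a time $k\le(K+1)n$. The distance at time $k$ is $\gtrsim w$, since the orbit is unlinked. The first property then covers the remaining times up to $(K+1)n$.

Now choose $w'\ll w$ such that all the approach distances of linked points are $\ll w'$. Let $n'$ be the first time at which an unlinked orbit comes within $w'$ of $\cC$. It is finite because there are no periodic intervals, and $n'\gg n$ by the second property. Move $t$ by at most $w'/n'$ to a parameter $t'$ at which one of these orbits lands on $\cC$ by time $n'$.

Up to time $n''=\lfloor n'/2H\rfloor$, the formerly unlinked orbits still stay $w'/2$ away from $\cC$. The linking segments have moved by $\ll w'$. So $(t',w',n'')$ is admissible, and linked points remain linked. By the second property, the orbit that lands on $\cC$ is now linked as well. We can thus increase the number of linked points indefinitely, which is absurd.
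\end{proof}

\begin{lemma}\label{lem:noentry}
In an irreducible family, at every parameter, all signed discontinuities are alive and no critical orbit meets a periodic interval.
\end{lemma}

\begin{proof}
Let $t_i\downarrow t$ be parameters without connections. At each of them $\beta^+$ has an infinite backward orbit. Pass to a subsequence along which the backward itineraries converge. For large $i$, the $n$-th preimage has the form $y_n-(t_i-t)z_n$ and lies in a fixed branch. So $(y_n^-)$ is a backward orbit of $\beta^-$ under $T_t$. Taking $t_i\uparrow t$ shows that $\beta^+$ is alive.

If the orbit of $e\in\cC^\pm$ met a periodic interval, Lemma~\ref{lem:basin} would show that $e$ is periodic. Then $e$ would lie in an iterate of this open interval, but these iterates contain no discontinuity.
\end{proof}

The main step is the following uniform estimate.

\begin{proposition}[Uniform decay]\label{prop:decay}
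Let $W$ be a compact parameter interval in an irreducible family. There is $K$ such that, for all $t\in W$ and $m\ge K$, some $k\in[m,Km]$ satisfies $k\ell_t(k)\le\frac12m\ell_t(m)$.
\end{proposition}

The proof occupies the next three subsections. Suppose that the proposition fails. Then there are sequences $t\in W$ and $m\to\infty$ such that $g=\ell_t(m)>0$ and, for every constant $K$,
\begin{equation}\label{eq:slowdecay}
\ell_t(k)\ge\frac{gm}{2k}\qquad(m\le k\le Km).
\end{equation}
Note that $g\le|I|/m\to0$. We will find a parameter with a transient discontinuity, contradicting Lemma~\ref{lem:noentry}. Put
\[
P=\cC\cup\{T_t^{m+1}(e):e\in\cC^\pm\}\subset I,\qquad\#P\le3r.
\]

\subsection{A gap with a long free flight}

\begin{lemma}\label{lem:anchor}
There are a point $x$ and numbers $w_0,n_0,\Delta$ with
\[
g\ll w_0\ll1,\qquad m\ll n_0,\qquad w_0/n_0\ll\Delta,\qquad H(m+1)\Delta\le g,
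\]
such that:
\begin{enumerate}[label=(\alph*)]
\item $x$ is transient for $T_s$ whenever $|s-t|\le\Delta$;
\item $B(x,w_0)$ pulls back $m$ steps under $T_t$, staying at least $\lambda$ away from $\partial I$;
\item $d(T_t^k(x),P)\ge w_0$ for $0\le k\le n_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $T=T_t$. Fix a constant $\Lambda\ge2$ and put $w=\Lambda g$. For a signed point $p$ of $P$, let $U_i(p)$ be the open interval of length $w$ adjacent to $T^i(p)$ on the side given by its sign. Let $n_p\in[1,\infty]$ be the first $i\ge1$ for which $U_i(p)$ meets $P$.

Every point $T^k(e)$ of a critical orbit is within $w$ of some $T^i(p)$ with $1\le i\le\min\{n_p,k\}$. To see this, take the last time before $k$ at which the orbit is within $w$ of $P$, and let $p$ be the nearest signed point of $P$ facing it. From then on the two orbits move together. By Lemma~\ref{lem:loss}(b), every point of
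\[
A_K=\bigcup_{m<k\le Km}F_k
\]
is therefore within $2w$ of some $T^i(p)$ with $1\le i\le\min\{n_p,Km+1\}$.

We claim that for some constant $K_1$, each $p$ is of one of two kinds.
\begin{itemize}
\item \emph{Confined:} for every $K$, the points $T^i(p)$ with $i\le\min\{n_p,Km\}$ lie within $w$ of the first $K_1m$ points of the orbit.
\item \emph{Free:} for every $K$, we have $d(T^i(p),P)>4w$ for $K_1m\le i\le Km$.
\end{itemize}
If $n_p\lesssim m$, then $p$ is confined. Suppose that $n_p\gg m$ and that $p$ is not free for any $K_1$. Then there are $p'\in P$ and times $i_1<i_2<\cdots$, each $\lesssim m$ and at least $m$ apart, at which the orbit of $p$ is within $4w$ of $p'$. Two of these orbit points, at times $i_a$ and $i_a+q$, differ by some $c$ with $|c|<w/2$. The corresponding intervals overlap, so
\[
U_{i+q}(p)=U_i(p)+c\qquad(i_a\le i<n_p-q).
\]
If $|c|\gtrsim w$, then for large $l$ the intervals $U_{i_l+\nu q}(p)$ with $|\nu|\le6w/|c|$ cover $p'$. This is impossible before time $n_p$. Hence $|c|\ll w$. Since $q\ge m$, the point $p$ is confined. This proves the claim.

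By \eqref{eq:slowdecay}, $|A_K|\ge\frac12gm(\log K-1)$. The part of $A_K$ near confined orbits, or near the first $(K_1+1)m$ points of free orbits, has measure at most $Cgm$, with $C$ independent of $K$. Choose $K$ so that the rest has measure at least $gm$. Then choose a constant $\eta\in(0,1)$ so that the $\eta g$-neighbourhood of $Z_{Km+1}$ has measure less than $gm$.

We obtain $x\notin X_{Km+1}$ with $d(x,Z_{Km+1})\ge\eta g$, which is within $2w$ of $T^i(p)$ for a free $p$ and some $(K_1+1)m<i\le Km+1$. Properties (b) and (c) follow, with $w_0=w$ and some $n_0\gg m$. Put $\Delta=\eta g/(2H(Km+1))$. If $x^+$ or $x^-$ were alive for $T_s$ with $|s-t|\le\Delta$, Lemma~\ref{lem:pull} would give $B(x,\eta g)\subset X_{Km+1}(t)$. This proves (a).

We have now met every requirement except $g\ll w_0$, for each constant $\Lambda$. A diagonal choice, with $\Lambda\to\infty$ slowly enough, meets this one too.
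\end{proof}

\subsection{Steering the gap to a close return}

We write $x_k=T_s^k(x)$ when the parameter $s$ is understood. A \emph{position} is a triple $(s,n,w)$ with $|s-t|\lesssim w_0/n_0$, $n\gtrsim n_0$ and $g\ll w\le w_0/2$, such that
\[
[x_k-4g,\ x_k+w]\cap P=\emptyset\qquad(0\le k\le n).
\]
Thus the orbit has a small clearance on its left and a wide one on its right. The triple $(t,n_0,w_0/2)$ is a position. A position is \emph{returning} if $|x_q-x|\le w/10$ for some $1\le q\le n$.

\begin{lemma}\label{lem:return}
There is a returning position.
\end{lemma}

\begin{proof}
We first show that a return at any time gives a return to $x$. Let $|s-t|\le\Delta$ and $i<i'$. Suppose that an interval longer than $2g$ pulls back into $B(x,w_0/2)$ both along the first $i$ letters and along the first $i'$ letters of the itinerary of $x$. By Lemma~\ref{lem:anchor}(b), both pullbacks extend $m$ steps further. Repeated use of Lemma~\ref{lem:loss}(a) shows that the last $i$ letters of the two words agree. Hence
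\begin{equation}\label{eq:back}
x_{i'-i}-x=x_{i'}-x_i.
\end{equation}

Suppose that no position is returning. A \emph{graze} of a position is a time $k\le n$ with $d(x_k,P)\ll w$. By \eqref{eq:back}, two grazes cannot occur at the same point of $P$. So we can choose a position $(s,n,w)$ with the largest possible number of grazes.

\emph{Claim. For any such position and any constant $K$, there is a constant $\delta>0$ such that $(s,Kn,\delta w)$ is a position.}

Let $d_k$ be the distance from $x_k$ to the nearest point of $P$ on its right. Call $d_k$ a record if it is smaller than all earlier values. Suppose that two records $d_i>d_{i'}$ in $(2g,w/10]$ occur at the same $p\in P$. Applying \eqref{eq:back} to the interval $(p-d_{i'},p)$ gives $x_{i'-i}-x=d_i-d_{i'}$, so $i'-i>n$. Thus boundedly many records up to time $Kn$ lie in $(2g,w/10]$. We can therefore choose $\delta\in(0,1/10)$ so that all records up to that time which do not exceed $\delta w$ are $\ll w$.

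Suppose that $[x_k-4g,x_k+\delta w]$ meets $P$ for a first time $k\le Kn$. Then $k>n$ and $d(x_k,P)\ll w$. Increase $s$ by an amount $\ll w/k$, so that $x_k$ lies more than $4g$ to the right of all points of $P$ at distance $\ll w$ from it. Earlier points move to the right by $\ll w$. We obtain a position $(s',k,\delta'w)$, for some constant $\delta'>0$, with one more graze. This contradiction proves the claim.

Now choose $w'$ with $g\ll w'\ll w$, such that the distances at all grazes are $\ll w'$. Let $n'$ be the first time $k$ at which $[x_k-4g,x_k+w']$ meets $P$. It is finite, since otherwise two close points of the orbit and \eqref{eq:back} would give a returning position. By the claim, $n'\gg n$.

Increase $s$ until $[x_k-4g,x_k]$ first meets $P$ for some $k\le n'$. This happens at some $s'$ with $0\le s'-s\le w'/n'$. Up to time $n''=\lfloor n'/2H\rfloor$, the orbit has moved to the right by at most $w'/2$. So $(s',n'',w'/3)$ is a position. The grazing points have moved by $\ll w'$, so this position also has the largest possible number of grazes. But it violates the claim at time $k\lesssim n''$.
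\end{proof}

\subsection{Removing a discontinuity}

\begin{proof}[Proof of Proposition~\ref{prop:decay}]
Take a returning position $(s_0,n,w)$. Put $c=x_q-x$, and let $\omega$ be the word of $x$ up to time $q$. We first arrange that $c\ge0$.

\emph{Case 1: $q\gtrsim n_0$.} If $c<0$, increase $s_0$ by $|c|/z_q$, which makes $c=0$. So we may assume that $0\le c\le w/10$, and that $[x_k-4g,x_k+0.9w]$ misses $P$ for $k\le q$.

\emph{Case 2: $q\ll n_0$.} By Lemma~\ref{lem:anchor}(c) and \eqref{eq:speed}, there is $n_1\gtrsim n_0$ such that $d(x_k,P)\ge w_0/2$ for $k\le n_1$. We will use only this two-sided clearance and $|c|\le w_0/20$. So by symmetry we may assume that $c\ge0$.

\emph{Choice of the parameter.} Put $t^*=s_0-c/z_q$. By Lemma~\ref{lem:closing}, $T_{t^*}$ has a maximal periodic interval $C=(L,R)$ with word $\omega$. It contains $(x+c,x+0.9w)$ in Case 1, and $B(x,w_0/3)$ in Case 2. The iterates $C_i=T_{t^*}^i(C)$ are translates of $C$, and we use these translations to give coordinates to points. For all $i$ in some residue class modulo $q$, the right endpoint of $C_i$ is a discontinuity $\beta$.

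As long as the $T_s$-orbit of $x$ follows $\omega\omega\cdots$, its $i$-th point has coordinate
\[
\xi_i=x+(s-t^*)z_i.
\]
For $k$ in the above residue class put $s_k=t^*+(R-x)/z_k$. If $c>0$, take the largest such $k$ with $s_k\ge s_0$. In Case 1 we have $k\ge q$, since $9c\le R-x$. In Case 2 we have $k\ge n_1-q$, since the $T_{s_0}$-orbit advances by $c$ in each period and stays $w_0/2$ away from $\beta$ up to time $n_1$. Moreover,
\[
0\le s_k-s_0<s_k-s_{k+q}=(s_{k+q}-t^*)\frac{z_q}{z_k}<\frac c{z_k}\lesssim\frac w{n_0}.
\]
If $c=0$, take $k\ge n_0$ so large that $s_k-s_0\le w/n_0$.

From now on let $s=s_k$ and $x_i=T_s^i(x)$. Then $|s-t|\ll\Delta$ and $s>t^*$. Put
\[
\rho=H(m+1)(s-t^*)+3g.
\]
Since $k\gg m$, we have $\rho\to0$. We check that the orbit follows $\omega\omega\cdots$ until it reaches $x_k=\beta$, and that each $1\le i\le k$ satisfies at least one of the following:
\begin{enumerate}[label=(\roman*)]
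\item $\xi_i\ge L+\rho$;
\item the points $x_i,\dots,x_{i+m}$ are more than $4g$ away from $P$.
\end{enumerate}

In Case 1 we have $s-t^*\lesssim w/n_0$, so $\rho\ll w$. While $\xi_i\le x+w/2$, the point $x_i$ lies to the right of $T_{s_0}^{\,i\bmod q}(x)$ by at most $w/2$. It is therefore in the correct branch and more than $4g$ away from $P$. After that it lies in $C_i$ until time $k$. If (i) fails, then $\xi_{i+m}\le L+2\rho\le x+w/2$, so (ii) holds.

In Case 2, $x_i\in C_i$ for all $i<k$, and (i) holds for $i\ge H(m+1)$. For smaller $i$, (ii) follows from Lemma~\ref{lem:anchor}(c), because $m|s-t|\ll w_0$.

\emph{The gap is never filled.} Suppose that $x_i^+$ or $x_i^-$, with $1\le i\le k$, has an alive preimage outside the branch of $x_{i-1}$. Then $x_i$ has two pasts of length $m+1$ with different last letters. One comes from this preimage. The other comes from the orbit of $x$, extended backwards by Lemma~\ref{lem:anchor}(b).

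Assume (i). Then $V=(x_i-\rho,x_i)$ is contained in $C_i$. By Lemma~\ref{lem:noentry}, it meets no critical orbit of $T_{t^*}$. By Lemma~\ref{lem:pull}, $V$ pulls back under $T_{t^*}$ along the first past. It also pulls back along the periodic word. Hence $(x_i-3g,x_i)$ pulls back $m+1$ steps along both under $T_s$. Lemma~\ref{lem:loss}(a) gives $3g\le2g$, a contradiction.

Assume (ii). If $B(x_i,2g)$ missed $Z_{m+1}(t)$, it would pull back under $T_t$ along both pasts by Lemma~\ref{lem:pull}. This would give $4g\le g$. So $x_i$ is within $2g$ of some $T_t^l(e)$ with $1\le l\le m+1$. Iterate the first point by $T_s$ and the second by $T_t$. By (ii), they stay in the same branches and within $3g$ of each other for $m$ steps. After $m+1-l$ steps the second point is in $P$, contradicting (ii).

Since $x$ is transient for $T_s$, induction on $i$ shows that $x_k=\beta$ is transient. This contradicts Lemma~\ref{lem:noentry}.
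\end{proof}

\subsection{Proof of Theorem B}

Let $W$ and $K$ be as in Proposition~\ref{prop:decay}, and let $t\in W$. Put $m_0=K$ and choose $m_{i+1}\in(m_i,Km_i]$ with $m_{i+1}\ell_t(m_{i+1})\le\frac12m_i\ell_t(m_i)$. For $n\ge K^{i+1}$ we get
\[
|X_n(t)\setminus X(t)|\le\sum_{l\ge i}Km_l\,\ell_t(m_l)\le2^{1-i}K^2|I|.
\]
So the continuous functions $|X_n(t)|$ converge uniformly on $W$, and $|X(t)|$ is continuous. By Proposition~\ref{prop:periodic} it is positive on some interval. By Proposition~\ref{prop:thick}, some $t$ in this interval satisfies $N\eps_t(N)\ge c>0$ for infinitely many $N$. Given any integer $K'\ge1$, take $n=\lfloor N/K'\rfloor$. Since $n\ell_t(n)\to0$, for large $N$ we have $K'\ell_t(n)<\eps_t(N)\le\eps_t(K'n)$. \qed

\section{Small loss removes a discontinuity}\label{sec:C}

In this section we prove Theorem C. Here the absence of short near-connections protects the gap, and we obtain a definite proportion of parameters. Put $\eta=1/(24r)$. We will choose a large $\Lambda$ depending on $r$, and then $K$ large in terms of $\Lambda$, $r$ and $H$. Write $\ell_0=\ell_t(n)$, so that $\eps_t(Kn)>K\ell_0$ and $\lambda>K\ell_0$.

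\begin{lemma}\label{lem:unique}
Let $m\ge n$. Suppose that $\eps_s(m)\ge3\ell_0$ and $H(m+1)|s-t|\le\ell_t(m)$. If $B(y,3\ell_t(m))$ pulls back under $T_s$ along a word $\omega$ of length $m+1$, then every backward $T_s$-orbit of $y^\pm$ of length $m+2$ begins in the last branch of $\omega$.
\end{lemma}

\begin{proof}
Consider the last $m+1$ letters of such an orbit, and the maximal interval following them. If this interval has an endpoint in $\partial I$, its length is at least $\lambda$, since it meets $T_s(I)$. Otherwise both endpoints land on $\cC$ by time $m$, and its length is at least $\min\{\lambda,\eps_s(m)\}$. So its image overlaps $B(y,3\ell_t(m))$ in an interval of length at least $3\ell_t(m)>2\ell_t(m)$. By Lemma~\ref{lem:loss}(a), the last letters agree.
\end{proof}

\begin{proof}[Proof of Theorem C]
\emph{Step 1: the loss is constant for a while.} Let $2n+1\le k\le9n$ and $y_k\in F_k$. Choose successive preimages $y_i\in F_i$. By Lemma~\ref{lem:loss}(b),
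\begin{equation}\label{eq:chain}
d(y_i,Z_{i+1})\le2\ell_0,\quad\text{and hence}\quad d(y_i,\cC)\ge(K-2)\ell_0,\qquad n<i\le k.
\end{equation}
Lemma~\ref{lem:unique}, with $s=t$ and $m=n$, shows that $y_k$ is the only preimage of $T(y_k)$ in $X_{n+1}$. So $T$ maps $F_k$ injectively into $F_{k+1}$. Put $m=2n+1$ and $g=\ell_t(m)>0$. Then $\ell_t(k)=g$ for $m\le k\le3m$.

\emph{Step 2: a persistent gap.} The sets $F_k$ with $2m\le k<3m$ have total measure $mg$. The $\eta g$-neighbourhood of $Z_{3m}$ has measure at most $mg/2$. Choose $x$ in one of these sets with $d(x,Z_{3m})\ge\eta g$. Put
\[
\Delta=\frac{\eta g}{10Hm},\qquad J_t=B(t,\Delta),\qquad n_0=(K-9)n.
\]
For every $s\in J_t$ we have the following three properties.
\begin{itemize}
\item Every point within $\eta g/2$ of $x$ is transient. Otherwise Lemma~\ref{lem:pull} gives $x\in X_{3m}(t)$.
\item The interval $B(x,5g)$ pulls back $m$ steps, by \eqref{eq:chain}.
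\item We have $\eps_s(Kn)\ge K\ell_0/2$, and the orbit of $x$ stays $K\ell_0/2$ away from $\cC$ up to time $n_0$. This follows from \eqref{eq:speed}, since $x$ is within $2\ell_0$ of $Z_{9n}(t)$.
\end{itemize}

\emph{Step 3: an unobstructed approach.} Let $W=B(t,\Delta/2)$, $w=\Lambda g$ and $\kappa=10r/\Lambda$. Choose $\Lambda$ so that $\kappa<1/100$ and $C\kappa\le1/2$ in Lemma~\ref{lem:slow}. For large $K$ we have $6w\le n_0\Delta$ and $2w<K\ell_0/2$, so that lemma applies. Thus at least half of $W$ consists of parameters $s$ that are not $(w,\kappa)$-slow, have no connections, and for which the orbit of $x$ avoids $\cC$.

Fix such an $s$ and put $d_k=d(T_s^k(x),\cC)$. Consider the first $2r+1$ record minima of $d_k$ below $2w$. Suppose that each is less than $5g$ below the preceding record. Then they all exceed $w$, and two of them occur on the same side of the same discontinuity. These two orbit points differ by at most $10rg=\kappa w$, so $s$ is slow. This contradiction shows that there is $k>n_0$ with
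\[
d_k<2w\qquad\text{and}\qquad d_i\ge d_k+5g\quad(0\le i<k).
\]

\emph{Step 4: aiming the gap.} Move $s$ by $d_k/z_k$ to the parameter $s^*$ at which $x$ lands on a discontinuity $\beta$ at time $k$. The earlier points stay at least $5g$ away from $\cC$.

Let $|s'-s^*|\le\eta g/(2z_k)$. The point $x'=x-(s'-s^*)z_k$ is transient for $T_{s'}$. Its orbit lands on $\beta$ at time $k$ and stays $4g$ away from $\cC$ until then. By Lemma~\ref{lem:unique}, each point of this orbit segment is transient. So $\beta$ is transient and $s'\notin E$.

Thus at least a proportion $\eta/(6\Lambda)$ of the interval $B(s,3w/z_k)\subset J_t$ lies outside $E$. The Vitali covering lemma gives $|J_t\setminus E|\ge\frac{\eta}{120\Lambda}|J_t|$.
\end{proof}

\section{Equidistribution and future work}\label{sec:equi}

\subsection{Equidistribution}

We use two classical facts. An IET without periodic points splits into finitely many minimal components, each a finite union of intervals \cite[\S14.5]{KH}. A minimal subshift is uniquely ergodic if it has an invariant probability measure $\mu$ with $\limsup_n n\min\mu[\omega]>0$, where the minimum is over the words $\omega$ of length $n$ that occur in it \cite{Bo92}.

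\begin{proof}[Proof of the second assertion of Main Theorem I]
For almost every $t$, the map $T_t$ has no connections and is of finite type. Its restriction to $X$ is then an IET. So every orbit enters one of finitely many minimal components, each a finite union of intervals and carrying Lebesgue measure as an invariant measure. It remains to show that they are uniquely ergodic.

Orbits in a component are concatenations of the words of an induced map $G$, so it is enough to treat $G$. There are countably many induced families. We may therefore assume that $G$ is of finite type, say $X(G)=X_{n_0}(G)$, and that it satisfies the conclusion of Proposition~\ref{prop:thick}. Since $G$ is irreducible, $X(G)$ is a single minimal component. By Lemma~\ref{lem:pull}, its boundary lies in $Z_{n_0}$.

If some point of $X(G)$ follows a given word of length $n$, then so does a subinterval of $X(G)$ each of whose endpoints lies in $\partial X(G)$ or lands on a discontinuity before time $n$. For large $n$, its length is at least $\eps(n+n_0)$. So the criterion of \cite{Bo92} applies to the subshift of itineraries. Itineraries separate points, because there are no periodic intervals. Hence $G$ is uniquely ergodic.
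\end{proof}

\subsection{Future work}

Our proof uses compactness and gives no quantitative bound on the exceptional directions.

\begin{question}
On a fixed rational table, do the directions of infinite type have Hausdorff dimension less than one?
\end{question}

Positivity of the speeds enters through \eqref{eq:speed} at every step. Without it, a line of maps can leave an infinite type subsystem unchanged, so some hypothesis is needed.

\begin{question}
Which lines in the space of ITMs meet the infinite type maps in a set of positive length?
\end{question}

\appendix
\section{Coding the billiard}\label{app}

\begin{proof}[Proof of Main Theorem II]
Fix $\theta_0$ such that no direction in $D\theta_0$ is parallel to a wall. This excludes finitely many directions, so it suffices to work near $\theta_0$. Represent $Q\times\{d\}$ by the copy $d^{-1}Q$, and rotate so that $\theta_0$ is vertical. After a constant change of speed, a nearby direction has velocity $(t,1)$ in every copy. A reflection becomes a jump to another copy by a translation that does not depend on $t$. A trajectory passing near a singular point makes a bounded number of reflections there, since its unfolding sweeps an angle of at most $\pi$ around that point.

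By compactness, there are finitely many disjoint compact horizontal segments, away from the walls, whose interiors are met by every vertical trajectory and by every one-sided limit of such trajectories. Fix a small $\sigma>0$. Whenever a vertical trajectory can arrive at a singular point $p$ of some copy, add a very short horizontal segment centred at distance $\sigma$ below $p$. We call it a \emph{gate}. Let $\Sigma$ be the union of all these segments.

If $u$ is the horizontal coordinate, we use the coordinate $x=u+t\sigma$ on the gates and $x=u$ on the other segments. The trajectory aimed at $p$ then crosses its gate at a coordinate that does not depend on $t$.

Follow the vertical trajectory of $q\in\Sigma$ until it next meets the interior of $\Sigma$, after a time $\tau$. Unless $q$ is the centre of a gate, it meets no singular point on the way. So for nearby points and small $t$, this passage is
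\[
x\longmapsto x+\gamma+t(\tau-\sigma_0+\sigma_1).
\]
Here $\sigma_0=\sigma$ if the initial segment is a gate and $\sigma_0=0$ otherwise, and $\sigma_1$ is defined in the same way for the final segment. If $q$ is the centre of a gate, the same holds on each side of $q$. For small $\sigma$, every passage from a gate takes longer than $\sigma$, so the coefficient of $t$ is positive.

By compactness, we can cut $\Sigma$ into finitely many half-open intervals, each mapped by one such passage into a compact subset of the interior of $\Sigma$. This defines a twisting family $T_t$ for small $t$. Every billiard trajectory meets $\Sigma$ within a bounded time, and from then on it follows an orbit of $T_t$, with passage times that are constant on branches.

If $T_t$ is of finite type, every trajectory passes through $X(T_t)$ within a bounded time, and the points of $X(T_t)$ have arbitrarily long pasts. So the direction is of finite type. Equidistribution of a $T_t$-orbit in a minimal component gives equidistribution of the trajectory with respect to the normalized suspension of Lebesgue measure on that component. This measure is absolutely continuous on $M$. Both assertions now follow from Main Theorem I.
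\end{proof}

\end{document}
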